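# A disproof of the triangulation conjecture without Floer theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manolescu proved that no homology 3-sphere of Rokhlin invariant one has order two in the homology cobordism group. Consequently there are non-triangulable manifolds in every dimension at least five. We give a short proof that uses neither the Seiberg–Witten equations nor any Floer theory. Its ingredients are the Lichnerowicz formula, the Atiyah–Patodi–Singer index theorem, Sobolev embeddings and mod 2 Poincaré duality. The same argument constructs invariants $\alpha,\beta,\gamma$ of spin rational homology spheres with the duality, parity and monotonicity properties obtained by Manolescu and by Lin.

## 1. Introduction

Three- and four-manifolds are smooth, compact and oriented. Let $\Theta^H_3$ be the homology cobordism group. The Rokhlin invariant of a closed spin 3-manifold $Y$ is $\mu(Y)=\operatorname{sign}(Z)/8\in\mathbb Q/2\mathbb Z$, where $Z$ is any spin 4-manifold with boundary $Y$. For integral homology spheres it lies in $\mathbb Z/2$.

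**Theorem A.** *There is no element of order two and Rokhlin invariant one in $\Theta^H_3$. Hence, for every $n\ge5$, some closed topological $n$-manifold is not homeomorphic to a simplicial complex.*

The second sentence follows from the first by the theorem of Galewski–Stern and Matumoto [GS1, GS2, Mat]: if all closed topological manifolds of some dimension $n\geq 5$ are triangulable, then such an element exists. We quote this reduction, as the earlier proofs do.

**Theorem B.** *There are invariants $\alpha\ge\beta\ge\gamma$ of spin rational homology 3-spheres, with values in $\frac18\mathbb Z$, such that:*

1. *$\alpha(-Y)=-\gamma(Y)$, $\ \beta(-Y)=-\beta(Y)$ and $\gamma(-Y)=-\alpha(Y)$;*
2. *each of $\alpha(Y),\beta(Y),\gamma(Y)$ is congruent to $-\mu(Y)$ modulo $2\mathbb Z$;*
3. *if $W$ is a negative definite spin cobordism from $Y_0$ to $Y_1$, then $\beta(Y_1)\ge\beta(Y_0)+b_2(W)/8$, and likewise for $\alpha$ and $\gamma$.*

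*In particular, they are invariant under homology cobordism.*

### Previous proofs

Both theorems are due to Manolescu [M2]. His proof uses finite-dimensional approximation of the Seiberg–Witten flow and its equivariant Conley index [M1], relative Bauer–Furuta maps [M1, Kh], equivariant Spanier–Whitehead duality and Tate homology. Lin [L] gave a second proof by extending the monopole Floer homology of Kronheimer and Mrowka [KM], with its transversality, compactness and gluing theory, to Morse–Bott singularities. To my knowledge these are the only previous proofs.

### What is new

The statements are known; the proof is new. We attach to $Y$ an explicit function $f$ on a finite-dimensional space of eigenspinors. Reversing the orientation replaces $f$ by $-f$. Our invariants measure the cohomological size of the set $\{f>0\}$.

The disjointness of $\{f>0\}$ and $\{f<0\}$ gives an upper bound on these sizes. The lower bound comes from one estimate, Proposition 4. On a negative definite spin cobordism $W$, we assign to each nonzero spinor $\phi$ a $U(1)$-connection $a(\phi)$, taken from a fixed finite-dimensional space, so that
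$$\|D_{a(\phi)}\phi\|^2+f(\phi|_{\partial W})\ \ge\ c\,\|\phi\|_{H^1}^2 .$$

The connection is given by a formula and satisfies no differential equation. There is therefore no gauge fixing, moduli space, reducible solution or flow, and all group actions that enter the topology are free. We do not construct Floer groups, and we neither claim nor need that our invariants coincide with those of [M2] or [L].

Several ideas come from Seiberg–Witten theory, although none of its theorems are used.

- Pairing the Lichnerowicz formula with the self-dual form $\sigma(\phi)$ goes back to Witten [W].
- The $\operatorname{Pin}(2)$-equivariant finite-dimensional reduction follows Furuta [Fu].
- The spectral cutoff, the index correction and the use of the three classes $1,q,q^2$ follow Manolescu [M1, M2]. Inequalities like B(3) originate with Frøyshov [Fr].
- Lemma 1 is cohomological index theory in the sense of Fadell, Rabinowitz and Husseini [FR, FH]. The way we use it parallels Stoffregen's inequalities $\gamma(Y_1\#Y_2)\le\beta(Y_1)+\beta(Y_2)\le\alpha(Y_1\#Y_2)$ [S].

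### Conventions

Quaternions act on the right. Inner products are real and invariant under unit quaternions. An unlabelled norm is an $L^2$ norm, and $C$ denotes a constant that may change from line to line. We write $G=\operatorname{Pin}(2)=S^1\cup S^1j$.

## 2. A cohomological index

In this section (co)homology has coefficients in $\mathbb F_2$.

Let $E$ be a finite-dimensional quaternionic vector space, and let $P$ be a $G$-invariant open subset of its unit sphere $S(E)$. Then $P\to P/G$ is a principal $G$-bundle. Let $q\in H^1(P/G)$ be $w_1$ of the real line bundle associated with $G\to G/S^1=\{\pm1\}$. Let $v\in H^4(P/G)$ be $w_4(P\times_G\mathbb H)$. For $r=0,1,2$ put
$$h_r(P)=\min\{m\ge0:\ q^rv^m=0\text{ in }H^*(P/G)\}.$$
Clearly $h_0\ge h_1\ge h_2$.

**Lemma 1.** *Let $n=\dim_{\mathbb H}E$, and let $P,P'$ be invariant open subsets of such spheres.*

(a) *$h_r(S(E))=n$.*

(b) *If there is a continuous equivariant map $P\to P'$, then $h_r(P)\le h_r(P')$.*

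(c) *If $P,P'\subset S(E)$ and $r+r'\le2$, then $h_{r+r'}(P\cup P')\le h_r(P)+h_{r'}(P')$.*

(d) *If $P,P'\subset S(E)$ are disjoint, then $h_r(P)+h_{2-r}(P')\le n$.*

*Proof.* The case $n=0$ is trivial, so assume $n\ge1$.

(a) The closed $(4n-2)$-manifold $Q=S(E)/G$ is a bundle over $\mathbb{HP}^{n-1}$ with fibre $Sp(1)/G=\mathbb{RP}^2$. The class $q$ restricts to the generator on the fibre, and $v$ is the pullback of the generator on the base. By Leray–Hirsch, the classes $q^rv^m$ with $0\le r\le2$ and $0\le m<n$ form a basis of $H^*(Q)$. Also $v^n=0$.

(b) The classes $q$ and $v$ are natural.

(c) Put $X=(P\cup P')/G$. A class vanishing on $P/G$ lifts to $H^*(X,P/G)$, and one vanishing on $P'/G$ lifts to $H^*(X,P'/G)$. Their product lifts to $H^*(X,X)=0$.

(d) Suppose the inequality fails. Both indices are at most $n$, so there are $m,m'\ge0$ with $m+m'=n-1$ such that $q^rv^m\ne0$ on $P/G$ and $q^{2-r}v^{m'}\ne0$ on $P'/G$. Choose cycles $z$ in $P/G$ and $z'$ in $P'/G$ on which these classes evaluate to $1$.

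Both cycles are nonzero in $H_*(Q)$, and their dimensions add up to $4n-2$. Each homology group of $Q$ has dimension at most one, so Poincaré duality gives the intersection number $z\cdot z'=1$. But the cycles are disjoint. ∎

## 3. The function $f$ and the numbers $\delta_r$

### Spinors

Clifford multiplication $\rho$ is $\mathbb H$-linear and satisfies $\rho(e)^2=-|e|^2$. It is extended to forms by taking products of orthogonal covectors. The spinor bundle of a spin 3-manifold and the bundle $S^+$ of a spin 4-manifold are quaternionic line bundles. On both we use the convention $\rho(\mathrm{vol})=-1$.

In either dimension a spinor $\phi$ determines a real 2-form $\sigma(\phi)$, quadratic in $\phi$, by
$$\langle\sigma(\phi),\omega\rangle=\langle\rho(\omega)\phi\, i,\phi\rangle\qquad\text{for all 2-forms }\omega.$$
Since $ij=-ji$, we have
$$\sigma(\phi e^{i\theta})=\sigma(\phi),\qquad\sigma(\phi j)=-\sigma(\phi).\tag{1}$$

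### The function $f$

Let $Y$ be a spin rational homology sphere with a Riemannian metric. The coclosed 1-forms have an orthonormal basis $e_k$ with $*de_k=\nu_ke_k$. No $\nu_k$ is zero, because $b_1(Y)=0$. Call the metric *admissible* if $|\nu_k|\ge1$ for all $k$. Every metric becomes admissible after rescaling, and we use only admissible metrics.

For an integrable 2-form $\tau$ on $Y$, define two seminorms by
$$p_\pm(\tau)^2=\sum_{\pm\nu_k>0}\frac{e^{-2|\nu_k|}}{|\nu_k|}\Big(\int_Ye_k\wedge\tau\Big)^2 .$$
The norms $\|e_k\|_{L^\infty}$ and the eigenvalue counting function grow at most polynomially in $|\nu_k|$. Hence
$$p_\pm(\tau)\le C\|\tau\|_{L^1}.\tag{2}$$

Let $B$ be the Dirac operator of $Y$. For $K>0$ and a spinor $\psi$ of class $H^{1/2}$, put
$$f_K(\psi)=\langle B\psi,\psi\rangle_{L^2}+K\big(p_+(\sigma(\psi))-p_-(\sigma(\psi))\big).$$
This function is continuous, $G$-invariant and homogeneous of degree two. For $\lambda>0$, let $E_\lambda$ be the sum of the eigenspaces of $B$ with eigenvalue in $[-\lambda,\lambda]$. It is a finite-dimensional quaternionic vector space.

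The spinor bundle of $-Y$ is that of $Y$, with Clifford multiplication by covectors negated. Reversing the orientation therefore negates $B$ and preserves $\sigma(\psi)$ and $E_\lambda$. It also negates each $\nu_k$, so it exchanges $p_+$ and $p_-$. Thus *reversing the orientation replaces $f_K$ by $-f_K$.*

### The index theorem

Let $W$ be a spin 4-manifold whose boundary components $Y_\ell$ are as above. We always give $W$ a metric with disjoint product collars $[-1,0]\times Y_\ell$, oriented by $dt\wedge \mathrm{vol}_{Y_\ell}$, with the boundary at $t=0$.

The spinor bundle of $Y_\ell$ is $S^+|_{Y_\ell}$, with Clifford multiplication $e\mapsto\rho(dt)\rho(e)$. On the collar, the Dirac operator from $S^+$ to $S^-$ is $D=\rho(dt)(\partial_t-B)$. Write $\phi_\ell=\phi|_{Y_\ell}$. The pullback of $\sigma(\phi)$ to $Y_\ell$ is $\sigma(\phi_\ell)$.

Given numbers $\lambda_\ell>0$, let $\mathcal H$ be the space of $\phi\in H^1(W;S^+)$ such that each $\phi_\ell$ has no component in the eigenspaces of $B$ with eigenvalue greater than $\lambda_\ell$.

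**Index theorem** ([APS, Theorems 3.10, 4.2, 4.14]; see also [BW]). *The $\mathbb H$-linear operator $D:\mathcal H\to L^2(W;S^-)$ is Fredholm, and*
$$2\operatorname{ind}_{\mathbb H}D=-\frac{\operatorname{sign}(W)}8+\sum_\ell\xi(Y_\ell,\lambda_\ell).\tag{3}$$
*Here $\xi(Y,\lambda)$ depends only on $\lambda$ and the Riemannian spin manifold $Y$, and*
$$\xi(Y,\lambda)+\xi(-Y,\lambda)=2\dim_{\mathbb H}E_\lambda.\tag{4}$$

This is the Atiyah–Patodi–Singer formula for $D$, with $\int p_1$ eliminated by their signature formula. Explicitly,
$$\xi(Y,\lambda)=d_\lambda-\tfrac12(\dim_{\mathbb C}\ker B+\eta_B)-\tfrac18\eta_{\mathrm{sign}},$$
where $d_\lambda$ counts the eigenvalues of $B$ in $[0,\lambda]$ with complex multiplicity. Identity (4) holds because both eta invariants change sign with the orientation.

### The numbers $\delta_r$

For $r=0,1,2$ define
$$\delta_r(Y;K,\lambda)=2h_r\big(\{\psi\in S(E_\lambda):f_K(\psi)>0\}\big)-\xi(Y,\lambda).$$
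Then $\delta_0\ge\delta_1\ge\delta_2$. Applying (3) to a spin 4-manifold bounded by $Y$ shows that $\xi(Y,\lambda)\equiv\mu(Y)$ modulo $2\mathbb Z$. Therefore
$$\delta_r(Y;K,\lambda)\equiv-\mu(Y)\pmod{2\mathbb Z}.\tag{5}$$
The sets $\{f_K>0\}$ and $\{f_K<0\}$ are disjoint, so Lemma 1(d) and (4) give
$$\delta_r(Y;K,\lambda)+\delta_{2-r}(-Y;K,\lambda)\le0.\tag{6}$$
It remains to prove an inequality in the other direction.

## 4. The estimate

In Sections 4 and 5, $W$ is a spin 4-manifold with $b^+(W)=0$ and $\partial W=Y_1\sqcup Y_2$. The $Y_\ell$ are rational homology spheres with admissible metrics, and the metric on $W$ is fixed as above.

### Self-dual forms

Let $\mathcal S$ be the space of self-dual 2-forms on $W$ with finite Sobolev norm
$$\|\omega\|_*=\|\omega\|_{L^{4/3}}+\|\nabla\omega\|_{L^{4/3}}.$$
For $\omega\in\mathcal S$, let $\omega_\ell$ be its pullback to $Y_\ell$, and put
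$$\Gamma(\omega)=\sum_{\ell=1,2}\big(p_+(\omega_\ell)-2p_-(\omega_\ell)\big).$$
The factor 2 will let us use different values of $K$ at the two ends.

Integrate over a collar of width $\theta\le1$ and apply Hölder's inequality. With (2), this gives
$$p_\pm(\omega_\ell)\le C\|\omega_\ell\|_{L^1}\le C\big(\theta^{-1}\|\omega\|_{L^1}+\theta^{1/4}\|\omega\|_*\big),\tag{7}$$
with $C$ independent of $\theta$.

We give bounded subsets of $\mathcal S$ the $L^1$ topology. By (7), $\Gamma$ is continuous on them. By Rellich's theorem and reflexivity, closed balls of $\mathcal S$ are compact in this topology, and $\|\cdot\|_*$ is lower semicontinuous.

**Lemma 2.** *If $\omega\in\mathcal S$ is closed and nonzero, then $\Gamma(\omega)>0$.*

*Proof.* The form $\omega$ is closed and coclosed, so it is smooth in the interior of $W$. On a collar write $\omega=dt\wedge u(t)+*u(t)$, where $u(t)$ is a 1-form on $Y_\ell$ and $*$ is the Hodge star of $Y_\ell$. The equation $d\omega=0$ says that $d^*u=0$ and $\partial_tu=*du$. Hence
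$$u(t)=\sum_kc_ke^{\nu_kt}e_k,\qquad c_k=\int_{Y_\ell}e_k\wedge\omega_\ell .$$

Let $W_0$ be the complement of $(-1,0]\times\partial W$. On each component of $\partial W_0$, the pullback of $\omega$ is $db$, where
$$b=\sum_k\nu_k^{-1}c_ke^{-\nu_k}e_k.$$
Extend $b$ to a smooth 1-form on $W_0$. Then $\omega-db$ represents a class in $H^2(W_0,\partial W_0;\mathbb R)$. Its square is nonpositive because $b^+=0$. By Stokes' theorem,
$$0\ge\int_{W_0}(\omega-db)\wedge(\omega-db)=\int_{W_0}|\omega|^2-\int_{\partial W_0}b\wedge db .$$

Each boundary component contributes $\sum_k\nu_k^{-1}e^{-2\nu_k}c_k^2$ to the last integral. If $\nu_k<0$, admissibility gives $e^{-2\nu_k}\ge e^4e^{-2|\nu_k|}$. Therefore
$$\int_{W_0}|\omega|^2\le\sum_\ell\big(p_+(\omega_\ell)^2-e^4p_-(\omega_\ell)^2\big).\tag{8}$$

Put $x_\pm=p_\pm(\omega_1)+p_\pm(\omega_2)$. By (8),
$$x_-^2\le2\sum_\ell p_-(\omega_\ell)^2\le2e^{-4}x_+^2\le x_+^2/16.$$
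So $\Gamma(\omega)=x_+-2x_-\ge x_+/2$. If $x_+=0$, then also $x_-=0$ and all the $c_k$ vanish. Then $\omega$ vanishes on the collars, and by (8) also on $W_0$, contrary to hypothesis. ∎

A self-dual form is closed exactly when it is $L^2$-orthogonal to $da$ for every smooth 1-form $a$ supported in the interior of $W$. Call such an $a$ a *test form*. The next lemma says that finitely many test forms are enough for our purposes.

**Lemma 3.** *Let $\varepsilon,M>0$. For every sufficiently large $K$ there are test forms $a_1,\dots,a_N$ such that*
$$\varepsilon\|\omega\|_*+K\Gamma(\omega)+\sum_{m=1}^N\langle da_m,\omega\rangle_{L^2}^2\ \ge\ M$$
*for all $\omega\in\mathcal S$ with $\|\omega\|_{L^1}=1$.*

*Proof.* Throughout, consider only forms with $\|\omega\|_{L^1}=1$.

The closed ones with $\varepsilon\|\omega\|_*\le M$ form a compact set, on which $\Gamma$ is continuous and positive. Take any $K>0$ so large that $K\Gamma>M$ on this set. The other closed forms have $\varepsilon\|\omega\|_*>M$ and $\Gamma(\omega)>0$. So the set
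$$\mathcal A=\{\omega:\ \varepsilon\|\omega\|_*+K\Gamma(\omega)\le M\}$$
contains no closed form.

By (7) with $\theta$ small, there is a constant $C_K>0$ such that
$$\varepsilon\|\omega\|_*+K\Gamma(\omega)\ge\tfrac\varepsilon2\|\omega\|_*-C_K .$$
Hence $\mathcal A$ is bounded, and by lower semicontinuity it is compact.

For each $\omega\in\mathcal A$ there is a test form $a$ with $\langle da,\omega\rangle\neq0$. After scaling $a$, we have $\langle da,\omega\rangle^2>M+C_K$. This is an open condition on $\omega$, so finitely many test forms $a_1,\dots,a_N$ serve for all of $\mathcal A$. The required inequality then holds on $\mathcal A$. Outside $\mathcal A$ it holds by the definition of $\mathcal A$. ∎

### Choosing the connection

For a test form $a$, let $\nabla_a\phi=\nabla\phi+a\otimes\phi i$ and $D_a\phi=D\phi+\rho(a)\phi i$. We need three standard facts about $\phi\in H^1(W;S^+)$. By density it suffices to check them for smooth $\phi$.

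First, *$\sigma(\phi)$ is self-dual and $|\sigma(\phi)|=\sqrt2\,|\phi|^2$.* Indeed, anti-self-dual forms act trivially on $S^+\cong\mathbb H$. A suitable orthonormal basis of $\Lambda^+$ acts as $\sqrt2$ times left multiplication by $i,j,k$. It therefore carries $\phi$ to an orthogonal basis of $\phi^\perp$ consisting of vectors of length $\sqrt2\,|\phi|$. Since $\phi i\in\phi^\perp$, the formula follows.

Second, the Lichnerowicz formula [LM, Theorem II.8.17] reads
$$D_a^*D_a\phi=\nabla_a^*\nabla_a\phi+\tfrac s4\phi+\rho(da)\phi i,$$
where $s$ is the scalar curvature. Pair this with $\phi$ and integrate by parts. Since $a$ vanishes near $\partial W$, the boundary terms for $\|D_a\phi\|^2$ and $\|\nabla_a\phi\|^2$ are the integrals of $\langle(\partial_t-B)\phi,\phi\rangle$ and $\langle\partial_t\phi,\phi\rangle$ respectively. Hence
$$\|D_a\phi\|^2+\sum_\ell\langle B\phi_\ell,\phi_\ell\rangle=\|\nabla_a\phi\|^2+\int_W\frac s4|\phi|^2+\langle da,\sigma(\phi)\rangle.\tag{9}$$

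Third, there is a constant $C_0$, *independent of $a$*, such that
$$\|\sigma(\phi)\|_*\le C_0\big(\|\nabla_a\phi\|^2+\|\phi\|^2\big).\tag{10}$$
By (1), the derivative of $\sigma$ at $\phi$ vanishes in the direction $\phi i$. So $|\nabla\sigma(\phi)|\le C|\phi||\nabla_a\phi|$ pointwise. Hölder's inequality then gives
$$\|\sigma(\phi)\|_*\le C\|\phi\|_{L^4}\big(\|\nabla_a\phi\|+\|\phi\|\big).$$
Kato's inequality $|d|\phi||\le|\nabla_a\phi|$ and the embedding $H^1\subset L^4$ give $\|\phi\|_{L^4}\le C(\|\nabla_a\phi\|+\|\phi\|)$. This proves (10).

**Proposition 4.** *For every sufficiently large $K$ there are $c>0$ and test forms $a_1,\dots,a_N$ with the following property. For nonzero $\phi\in H^1(W;S^+)$ put*
$$a(\phi)=\sum_{m=1}^N\frac{\langle da_m,\sigma(\phi)\rangle}{\|\sigma(\phi)\|_{L^1}}\,a_m .$$
*Then for all $K_1,K_2\in[K,2K]$,*
$$\|D_{a(\phi)}\phi\|^2+f_{K_1}(\phi_1)+f_{K_2}(\phi_2)\ \ge\ c\,\|\phi\|_{H^1}^2 .$$

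*Proof.* Apply Lemma 3 with $\varepsilon=1/(2C_0)$ and $M=1+\frac14\max|s|$. Write $a=a(\phi)$ and $\omega=\sigma(\phi)$. Both sides of the desired inequality are homogeneous of degree two in $\phi$. So we may assume $\|\omega\|_{L^1}=1$, and then $\|\phi\|^2=1/\sqrt2<1$.

We have $\langle da,\omega\rangle=\sum_m\langle da_m,\omega\rangle^2$ and $K_\ell(p_+-p_-)\ge K(p_+-2p_-)$. Using (9), Lemma 3 and (10) in turn,
$$\begin{aligned}
\|D_a\phi\|^2+\sum_\ell f_{K_\ell}(\phi_\ell)
&\ge\|\nabla_a\phi\|^2-\tfrac14\max|s|+K\Gamma(\omega)+\sum_m\langle da_m,\omega\rangle^2\\
&\ge\|\nabla_a\phi\|^2+1-\varepsilon\|\omega\|_*\\
&\ge\tfrac12\big(\|\nabla_a\phi\|^2+\|\phi\|^2\big).
\end{aligned}$$

The coefficient of $a_m$ in $a(\phi)$ has absolute value at most $\|da_m\|_{L^\infty}$. So $a(\phi)$ is bounded in $L^\infty$ independently of $\phi$. The last expression is therefore at least $c\|\phi\|_{H^1}^2$ for a fixed $c>0$. ∎

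## 5. The cobordism inequality

**Proposition 5.** *Let $W$ be as in Section 4. For every sufficiently large $K$ there is $\Lambda$ such that*
$$\delta_r(Y_1;K_1,\lambda_1)+\delta_{2-r}(Y_2;K_2,\lambda_2)\ \ge\ b_2(W)/8$$
*for $r=0,1,2$, all $K_1,K_2\in[K,2K]$ and all $\lambda_1,\lambda_2\ge\Lambda$.*

*Proof.* Fix $K$, $c$ and $a(\phi)$ as in Proposition 4. Let $\mathcal H$ be the domain of $D$ defined by $\lambda_1,\lambda_2$, and let $S(\mathcal H)$ be its unit sphere in the $H^1$ norm.

*Step 1: truncate the boundary values.* For $\phi\in S(\mathcal H)$ write $\phi_\ell=\psi_\ell+\chi_\ell$, where $\psi_\ell$ is the orthogonal projection of $\phi_\ell$ to $E_{\lambda_\ell}$. By the boundary condition, $\chi_\ell$ involves only eigenvalues less than $-\lambda_\ell$.

Since $\sigma$ is quadratic, $\|\sigma(\phi_\ell)-\sigma(\psi_\ell)\|_{L^1}\le C\|\chi_\ell\|\|\phi_\ell\|$. By the trace theorem, $\|\phi_\ell\|\le C$. With (2), these give
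$$f_{K_\ell}(\phi_\ell)-f_{K_\ell}(\psi_\ell)\le-\lambda_\ell\|\chi_\ell\|^2+CK\|\chi_\ell\|\le\frac{C^2K^2}{4\lambda_\ell},$$
where $C$ does not depend on $\lambda_\ell$. Choose $\Lambda$ so that the right side is at most $c/4$ whenever $\lambda_\ell\ge\Lambda$.

Write $R(\phi)=\rho(a(\phi))\phi i$. Proposition 4 now gives
$$\|D\phi+R(\phi)\|^2+f_{K_1}(\psi_1)+f_{K_2}(\psi_2)\ge c/2\qquad\text{on }S(\mathcal H).\tag{11}$$

*Step 2: reduce to finite dimensions.* The map $R:S(\mathcal H)\to L^2(W;S^-)$ is continuous. By (1), $a(\phi e^{i\theta})=a(\phi)$ and $a(\phi j)=-a(\phi)$. Since $ji=-ij$, it follows that $R$ is $G$-equivariant. Its image is precompact, because the coefficients of $a(\phi)$ are bounded and $H^1\subset L^2$ is compact.

As $D$ is Fredholm, we can choose a finite-dimensional quaternionic subspace $V\subset L^2(W;S^-)$, with orthogonal projection $\pi$, such that
$$V+D\mathcal H=L^2(W;S^-),\qquad\|(1-\pi)R(\phi)\|^2<c/2\quad\text{on }S(\mathcal H).$$
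Let $U=D^{-1}(V)\subset\mathcal H$. Then $\dim_{\mathbb H}U-\dim_{\mathbb H}V=\operatorname{ind}_{\mathbb H}D$.

Define the equivariant map $F:S(U)\to V$ by $F(\phi)=D\phi+\pi R(\phi)$. By (11) and Pythagoras' theorem,
$$\|F(\phi)\|^2+f_{K_1}(\psi_1)+f_{K_2}(\psi_2)>0\qquad\text{on }S(U).$$

*Step 3: cover the sphere.* The last inequality shows that $S(U)$ is the union of the three invariant open sets
$$\{F\ne0\},\qquad\{f_{K_1}(\psi_1)>0\},\qquad\{f_{K_2}(\psi_2)>0\}.$$
Put $P_\ell=\{\psi\in S(E_{\lambda_\ell}):f_{K_\ell}(\psi)>0\}$. The maps $F/\|F\|$, $\psi_1/\|\psi_1\|$ and $\psi_2/\|\psi_2\|$ send the three sets equivariantly to $S(V)$, $P_1$ and $P_2$. By Lemma 1(a)–(c),
$$\dim_{\mathbb H}U=h_2(S(U))\le h_0(S(V))+h_r(P_1)+h_{2-r}(P_2).$$
Since $h_0(S(V))=\dim_{\mathbb H}V$, this says
$$\operatorname{ind}_{\mathbb H}D\le h_r(P_1)+h_{2-r}(P_2).$$

Multiply by two and substitute (3). The boundary consists of rational homology spheres, so the intersection form of $W$ is nondegenerate and $-\operatorname{sign}(W)=b_2(W)$. The proposition follows. ∎

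## 6. Proofs of the theorems

### Proof of Theorem A

Let $Y$ be an integral homology sphere with $2[Y]=0$. There is then a homology cobordism $W$ from $-Y$ to $Y$. It is spin, $b_2(W)=0$, and $\partial W=Y\sqcup Y$. The spin structure on $Y$ is unique.

Fix one admissible metric on $Y$. Apply Proposition 5 with $r=1$ to $W$ and to $-W$, using the same sufficiently large $K$, and then the same sufficiently large $\lambda$, at all four ends. We obtain
$$2\delta_1(Y;K,\lambda)\ge0,\qquad2\delta_1(-Y;K,\lambda)\ge0 .$$
By (6), $\delta_1(Y;K,\lambda)+\delta_1(-Y;K,\lambda)\le0$. Hence $\delta_1(Y;K,\lambda)=0$, and (5) gives $\mu(Y)=0$. ∎

### Proof of Theorem B

Let $W$ be a negative definite spin cobordism from $Y_0$ to $Y_1$, with any admissible metrics on its ends. Its boundary is $Y_1\sqcup-Y_0$. Proposition 5 and (6) give
$$\delta_r(Y_1;K_1,\lambda_1)\ge\delta_r(Y_0;K_0,\lambda_0)+b_2(W)/8\tag{12}$$
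whenever $K$ is sufficiently large, $K_0,K_1\in[K,2K]$ and $\lambda_0,\lambda_1\ge\Lambda(K)$.

First let $W$ be a cylinder on $Y$, with the same metric at both ends. Apply (12) twice, exchanging the two pairs of parameters. This shows that for every large $K$, the number $\delta_r(Y;K',\lambda)$ is constant on the set $K'\in[K,2K]$, $\lambda\ge\Lambda(K)$. So its limit as $\lambda\to\infty$ exists for large $K'$, and is constant on every interval $[K,2K]$ with $K$ large. We may therefore define
$$\delta_r(Y)=\lim_{K\to\infty}\lim_{\lambda\to\infty}\delta_r(Y;K,\lambda),$$
where both limits are of eventually constant functions. The relations (5), (6) and (12), and Proposition 5, pass to the limit.

Next apply (12), in both directions, to a cylinder with different admissible metrics at its ends. This shows that $\delta_r(Y)$ does not depend on the metric.

Put $(\alpha,\beta,\gamma)=(\delta_0,\delta_1,\delta_2)$, so that $\alpha\ge\beta\ge\gamma$. Property 2 is (5), which also shows that the values lie in $\frac18\mathbb Z$. Property 3 is (12). Proposition 5 for a cylinder gives $\delta_r(Y)+\delta_{2-r}(-Y)\ge0$, and together with (6) this is property 1. Finally, homology cobordism invariance follows by applying property 3 to $W$ and to $-W$. ∎
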